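\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathcal K}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\title{Radial symmetry for complex Monge--Amp\`ere equations\\
with arbitrary nonlinearity on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a bounded plurisubharmonic function on the unit ball of $\C^n$
with zero boundary values. We show that if $(dd^cu)^n=f(u)\,dV$ for some
locally bounded Borel function $f\ge0$, then $u$ is radial. This is the
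Gidas--Ni--Nirenberg theorem for the complex Monge--Amp\`ere operator.
The exponential case, conjectured by Berman and Berndtsson, was settled
recently by Chen--Ma and by Deng--Wang--Wang--Zhou. The proof rests on a
continuous symmetrization of plurisubharmonic functions. The same
construction gives uniqueness for the mean field equation on every balanced
strictly pseudoconvex domain, and a P\'olya--Szeg\H{o} principle on the
ball without circle invariance.
\end{abstract}

\section{Introduction}
We study the Dirichlet problem for a complex Monge--Amp\`ere equation whose
density is a function of the unknown. For the Laplacian, the theorem of
Gidas, Ni and Nirenberg \cite{GNN} says that solutions of one sign on a
ball are radial, whatever the Lipschitz nonlinearity. Its proof uses real
reflections, which destroy plurisubharmonicity in two or more variables.
Berman and Berndtsson conjectured that the conclusion survives for the
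exponential nonlinearity of K\"ahler--Einstein geometry
\cite[Conjecture~7.6]{BB22}. We show that it survives for every
nonlinearity.

Throughout, $n\ge2$, $B$ is the unit ball of $\C^n$, and $\D$ is the unit
disc. We put $dd^c=(i/2\pi)\partial\bar\partial$ and
$dV_0=(n!/\pi^n)dV$, so that $(dd^cu)^n=\det(u_{i\bar j})dV_0$ for smooth
$u$. For $S\subset\C^n$ we write $|S|=\int_SdV_0$; thus $|B|=1$. On a
smooth bounded strictly pseudoconvex domain $\Omega$, consider
\begin{equation}\label{eq:main}
 (dd^cu)^n=f(u)\,dV_0\quad\text{in }\Omega,
 \qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
A \emph{solution} is a bounded plurisubharmonic function that tends to zero
at $\partial\Omega$ and satisfies the equation in the sense of Bedford and
Taylor. All our densities are bounded, so solutions are continuous on
$\overline\Omega$ by \cite{Kol} and the comparison principle.

Chen and Ma proved that for $\Omega=B$ and $f(t)=\mu e^{-t}$, every solution
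in $C^\infty(\overline B)$ is radial, and hence a Fubini--Study potential
\cite[Theorem~1.1]{CM}. Deng, Wang, Wang and Zhou obtained this as well, and
extended it to bounded and finite-energy solutions by showing that these
are smooth \cite[Theorem~1.5 and Section~3]{DWWZ}. Both proofs combine a
Pohozaev identity with a Bochner formula for the Einstein metric $dd^cu$,
and so depend on the form of $f$. Our main result asks for no regularity,
monotonicity or strict positivity of $f$.

\begin{theorem}\label{thm:main}
Let $\Omega=B$.
\begin{enumerate}
\item[(1)] If $f:(-\infty,0]\to[0,\infty)$ is Borel and bounded on bounded
sets, then every solution of \eqref{eq:main} is radial.
\item[(2)] The same holds for $(dd^cu)^n=f(|z|,u)\,dV_0$ if
$f:[0,1)\times(-\infty,0]\to[0,\infty)$ is Borel and bounded on bounded
sets, and $f(r,t)$ is nonincreasing in $r$ and positive for $t<0$.
\end{enumerate}
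\end{theorem}

The monotonicity in (2) cannot be dropped. If $\sigma$ is an automorphism
of $B$ that moves the origin, then $u=|\sigma|^2-1$ is a nonradial solution
for $f(r,t)=\min\{C,(-t/(1-r^2))^{n+1}\}$ with $C$ large.

The method applies to other domains. Write
$z=(x,y)\in\C^k\times\C^{n-k}$, where $1\le k\le n$. We call $\Omega$
\emph{balanced in $x$} if $(\tau x,y)\in\Omega$ whenever $(x,y)\in\Omega$
and $|\tau|\le1$. For $k=n$ the variable $y$ is absent, and $\Omega$ is
called balanced.

\begin{theorem}\label{thm:circle}
Let $\Omega$ be a smooth bounded strictly pseudoconvex domain that is
balanced in $x$. Let $f$ be as in Theorem~\ref{thm:main}(1) and positive on
$(-\infty,0)$. Then every solution of \eqref{eq:main} satisfies
$u(e^{i\theta}x,y)=u(x,y)$ for all $\theta\in\R$.
\end{theorem}

This has a consequence for the mean field equation
\begin{equation}\label{eq:mean-field}
 (dd^c\varphi)^n=\frac{e^{-\gamma\varphi}\,dV_0}
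 {\int_\Omega e^{-\gamma\varphi}\,dV_0},
 \qquad\varphi|_{\partial\Omega}=0,
\end{equation}
which is solvable for $0<\gamma<n+1$ by \cite[Theorem~7.2]{BB22}. Beyond
the ball, Lu and Phung proved uniqueness for small $\gamma$ on hyperconvex
domains \cite[Theorem~1.2]{LP}. On circled domains, Guedj, Kolev and
Yeganefar proved uniqueness among circle-invariant solutions, assuming that
the domain is strictly convex in the metric of a solution \cite{GKY}. On
balanced domains we need none of these restrictions.

\begin{corollary}\label{cor:unique}
Let $\Omega$ be a smooth bounded strictly pseudoconvex balanced domain. For
every $\gamma>0$, equation \eqref{eq:mean-field} has at most one solution.
It therefore has exactly one when $0<\gamma<n+1$.
\end{corollary}

Let $\mathcal E_0(\Omega)$ be the class of bounded plurisubharmonic
functions with zero boundary limits and finite Monge--Amp\`ere mass. Let
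$\mathcal E^1(\Omega)$ be Cegrell's class of their decreasing limits with
bounded energy \cite{Ceg98}, where
$$
 E(v)=\int_\Omega(-v)(dd^cv)^n .
$$
Berman and Berndtsson showed that Schwarz symmetrization does not increase
the energy of a circle-invariant function on $B$ \cite{BB14}. Without the
invariance, the Schwarz symmetrization need not be plurisubharmonic. The
following substitute always exists.

\begin{theorem}\label{thm:PS}
For every $u\in\mathcal E^1(B)$ there is a radial $v\in\mathcal E^1(B)$ with
$$
 E(v)\le E(u),\qquad |\{v<t\}|\ge|\{u<t\}|\quad\text{for all }t<0.
$$
If $u\in\mathcal E_0(B)$ has total mass $\int_B(dd^cu)^n=\lambda^n$ with
$\lambda>0$, then
\begin{equation}\label{eq:volume}
 |\{u<t\}|\le e^{nt/\lambda}\quad\text{for all }t<0.
\end{equation}
\end{theorem}

Thus any bound for $\int_B\Phi(-u)\,dV_0$ on a sublevel set of the energy,
with $\Phi$ nondecreasing, reduces to radial functions with no loss in the
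constant. Estimate \eqref{eq:volume} is an equality for
$\max\{\lambda\log|z|^2,t-1\}$. It was proved with the additional factor
$\exp(\sum_{j=1}^n1/j)$ in \cite[Theorem~1.3 and Corollary~1.4]{DWWZ}.

Several earlier ideas enter the proof. Deducing symmetry of a critical point
from a continuous rearrangement is Brock's method \cite{Brock}. In the
plane, an isoperimetric proof of symmetry for nonnegative nonlinearities is
due to Lions \cite{Lions}; see also \cite{Serra}. Our rearrangement solves
a homogeneous Monge--Amp\`ere equation over a disc with rotating boundary
data, a problem studied on the Riemann sphere by Ross and Witt Nystr\"om in
connection with the Hele-Shaw flow \cite{RWN}. Berndtsson's theorem on
Bergman kernels \cite{Bern} was combined with the linearity of the energy
along geodesics in \cite{BB14,BB22,GKY}, for circle-invariant functions.
The point here is that rotating boundary data create a circle symmetry in
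one more variable, even when $u$ has none.

The paper is arranged as follows. Section~\ref{sec:sections} shows that the
parallel sections of a balanced pseudoconvex domain lose volume as they move
away from the origin. In Section~\ref{sec:envelope} we use this to deform
$u$ at constant energy, without decreasing the volume of any sublevel set.
For a solution with positive density these volumes must stay constant, and
Section~\ref{sec:symmetry} deduces Theorem~\ref{thm:circle} and
Theorem~\ref{thm:main}(2). That section also proves
Corollary~\ref{cor:unique} and Theorem~\ref{thm:PS}.
Section~\ref{sec:vanishing} treats nonlinearities that vanish and completes
the proof of Theorem~\ref{thm:main}.

\section{Sections of balanced domains}\label{sec:sections}

We write $\vol$ for Lebesgue measure in any dimension. If
$\mathcal D\subset\C^N\times\C^l$ is pseudoconvex, with fibres
$\mathcal D_w\subset\C^N$, then the logarithm of the Bergman kernel of
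$\mathcal D_w$ on the diagonal is plurisubharmonic on $\mathcal D$
\cite[Theorem~1.1]{Bern}. The kernel of a bounded balanced domain at the
origin is the reciprocal of its volume. Hence
\begin{equation}\label{eq:berndtsson}
 w\longmapsto-\log\vol\mathcal D_w\quad\text{is plurisubharmonic}
\end{equation}
on the projection of $\mathcal D$, provided that the fibres are bounded and
balanced.

\begin{lemma}\label{lem:sections}
Let $D\subset\C^k\times\D$ be a bounded balanced pseudoconvex domain, and
put $A(r)=\vol\{x:(x,r)\in D\}$. Then $A$ is nonincreasing on $(0,1)$. If
$$
 A(1^-)>0\quad\text{and}\quad
 \liminf_{r\uparrow1}\frac{A(r)-A(1^-)}{1-r}=0,
$$
then $A$ is constant on $(0,1)$.
\end{lemma}

\begin{proof}
Since $D$ is open and balanced, $r^{-2k}A(r)=\vol\{x:r(x,1)\in D\}$ is
nonincreasing and right-continuous. Introduce the mean
$$
 \bar A(r)=\frac2{r^2}\int_0^rA(\rho)\rho\,d\rho
 =\frac{\vol\{(x,\tau)\in D:|\tau|<r\}}{\pi r^2}.
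$$
Its right derivative satisfies $r\bar A'=2(A-\bar A)$. Apply
\eqref{eq:berndtsson} to the set of $(x,\tau,w)\in D\times\C$ with
$|\tau|<|e^w|$. It shows that $\log\bar A(e^s)$ is concave for $s<0$. This
function is bounded as $s\to-\infty$, because $D$ is a bounded neighborhood
of the origin, so it is also nonincreasing. Its right derivative is
$2(A/\bar A-1)$. Thus $\bar A$ and $A/\bar A$ are both nonincreasing, and so
is their product $A$.

The monotonicity of $A/\bar A$ also gives
$A(r)\ge A(1^-)\bar A(r)/\bar A(1)$. Therefore
$$
 \liminf_{r\uparrow1}\frac{A(r)-A(1^-)}{1-r}
 \ge\frac{2A(1^-)}{\bar A(1)}\bigl(\bar A(1)-A(1^-)\bigr).
$$
Under the stated hypotheses the mean of $A$ equals its infimum, so $A$ is
constant.
\end{proof}

\section{The auxiliary envelope}\label{sec:envelope}

Let $\Omega$ be as in Theorem~\ref{thm:circle}. Fix a smooth strictly
plurisubharmonic defining function $\psi$. By averaging we take it
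invariant under $x\mapsto e^{i\theta}x$, and on $B$ we take a multiple of
$|z|^2-1$. Set
$$
 \K=\{v\in C(\overline\Omega):v\text{ is plurisubharmonic in }\Omega,\
 \psi\le v\le0\}\subset\mathcal E_0(\Omega).
$$
By the comparison principle, any given solution belongs to $\K$ once $\psi$
is multiplied by a large constant.

For $v,w\in\mathcal E_0(\Omega)$, integration by parts \cite{Ceg04} gives
\begin{equation}\label{eq:energy}
 E(v)-E(w)=\sum_{j=0}^n\int_\Omega(w-v)(dd^cv)^j\wedge(dd^cw)^{n-j}
 \ge(n+1)\int_\Omega(w-v)(dd^cw)^n,
\end{equation}
the terms of the sum being nondecreasing in $j$. If $v,w\ge2\psi$, the mixed
measures have mass at most $\int_\Omega(2dd^c\psi)^n$. On such functions $E$
is therefore Lipschitz for the uniform norm.

For an annulus and rotation-invariant data, the last assertion below is the
linearity of energy along geodesics \cite{BB22,Rash}. We prove the version
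that we need.

\begin{proposition}\label{prop:envelope}
Let $X\subset\C$ be a disc or an annulus, and let
$\varphi\in C(\overline\Omega\times\partial X)$ satisfy
$\varphi(\cdot,\tau)\in\K$ for each $\tau$. Extend $\varphi$ by zero to
$\partial\Omega\times\overline X$. Let $U$ be the supremum of the
plurisubharmonic functions on $\Omega\times X$ whose upper limits at the
boundary are at most $\varphi$. Then:
\begin{enumerate}
\item[(1)] $U$ is plurisubharmonic and continuous up to the boundary, with
boundary values $\varphi$, and $U_\tau=U(\cdot,\tau)\in\K$;
\item[(2)] a common modulus of continuity of $\psi$ and all the
$\varphi(\cdot,\tau)$ is one for every $U_\tau$;
\item[(3)] $E(U_\tau)$ is continuous on $\overline X$ and harmonic in $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\psi$ is a competitor, and $U$ is at most the harmonic
extension of $\varphi$ in $\tau$. In particular $\psi\le U\le0$. For
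$\tau_0\in\partial X$, let $b$ be harmonic in $X$ with boundary values
$-|\tau-\tau_0|$. Given $\delta>0$, the function
$\varphi(z,\tau_0)-\delta+Cb(\tau)$ is a competitor for large $C$. So $U$
has limit $\varphi$ at every boundary point. An envelope with this property
is continuous \cite{Walsh} and satisfies $(dd^cU)^{n+1}=0$ \cite{BT}. This
proves (1).

Let $\omega$ be a modulus as in (2), and let $\xi\in\C^n$. If
$z+\xi\in\partial\Omega$, then $-\omega(|\xi|)\le\psi(z)\le U(z,\tau)$. We
therefore obtain a competitor by taking
$\max\{U(z,\tau),U(z+\xi,\tau)-\omega(|\xi|)\}$ where $z+\xi\in\Omega$, and
$U$ elsewhere. This proves (2).

For (3), first let $V$ be continuous and plurisubharmonic on
$\Omega\times X$, and equal to $2\psi(z)$ for $z$ outside a compact subset
of $\Omega$. Put $T=\sum_{j=0}^n(dd^cV)^j\wedge(2dd^c\psi)^{n-j}$. Since
$(dd^c\psi)^{n+1}=0$, we have $(dd^cV)^{n+1}=dd^c((V-2\psi)T)$. For
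$\eta\in C_c^\infty(X)$ it follows that
\begin{equation}\label{eq:push}
 \int_{\Omega\times X}\eta\,(dd^cV)^{n+1}
 =\int_{\Omega\times X}(V-2\psi)\,T\wedge dd^c\eta
 =-\int_XE(V_\tau)\,dd^c\eta.
\end{equation}
Indeed, only derivatives in $z$ contribute to $T\wedge dd^c\eta$, as one
sees by smoothing $V$. By \eqref{eq:energy} the integral over the fibre is
$E(2\psi)-E(V_\tau)$, and $\int_Xdd^c\eta=0$.

Apply this to $V^\delta=\max\{U-\delta,2\psi\}$ and
$W^\delta=\max\{V^\delta,-3\delta\}$, which equal $2\psi$ where
$\psi>-\delta/2$. On $\{\psi<-\delta\}$ we have $V^\delta=U-\delta$, and on
$\{\psi>-3\delta/2\}$ we have $V^\delta=W^\delta$. These open sets cover
$\Omega\times X$, so
$$
 0\le(dd^cV^\delta)^{n+1}\le(dd^cW^\delta)^{n+1}.
$$
As $\delta\to0$, we have $E(V^\delta_\tau)\to E(U_\tau)$ uniformly, while
$0\le E(W^\delta_\tau)\le3\delta\int_\Omega(2dd^c\psi)^n$. Thus
\eqref{eq:push} gives $\int_XE(U_\tau)\,dd^c\eta=0$ for every $\eta\ge0$.
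Continuity of $E(U_\tau)$ follows from (1).
\end{proof}

Now fix $u\in\K$. Let $U$ be the envelope over $X=\D$ with the data
$$
 \varphi(x,y,\tau)=u(\bar\tau x,y),\qquad|\tau|=1,
$$
and write $u_r=U(\cdot,r)$ for $0\le r\le1$. Thus $u_1=u$. All the boundary
functions have the same energy, so
\begin{equation}\label{eq:constant-energy}
 E(u_r)=E(u)\qquad(0\le r\le1).
\end{equation}
The data, and hence $U$, are invariant under
$(x,y,\tau)\mapsto(e^{i\theta}x,y,e^{i\theta}\tau)$. Consequently
$\zeta\mapsto U(\zeta x,y,\zeta\tau)$ is radial and subharmonic on $\D$,
hence a convex nondecreasing function of $\log|\zeta|$. For $t<0$, the set
$$
 D_{t,y}=\{(x,\tau):(x,y)\in\Omega,\ |\tau|<1,\ U(x,y,\tau)<t\}
$$
is therefore empty or a bounded balanced pseudoconvex domain. Put
$A_{t,y}(r)=\vol\{x:u_r(x,y)<t\}$. Lemma~\ref{lem:sections} and Fatou's
lemma give
\begin{equation}\label{eq:monotone}
 A_{t,y}(r)\ge A_{t,y}(1^-)\ge A_{t,y}(1)\qquad(0<r<1).
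\end{equation}

\begin{proposition}\label{prop:variation}
The limit $h=\lim_{s\downarrow0}(u-u_{e^{-s}})/s$ exists in $L^1(\Omega)$
and has the following properties.
\begin{enumerate}
\item[(1)] If $(dd^cu)^n$ has a bounded density, then
$\int_\Omega h\,(dd^cu)^n\le0$.
\item[(2)] For every bounded Borel function $g\ge0$,
$\int_\Omega h\,g(u)\,dV\ge0$. If equality holds, then $A_{t,y}$ is constant
on $(0,1]$ for almost every $(t,y)$ with $t<0$, $g(t)>0$ and
$A_{t,y}(1)>0$.
\item[(3)] If $\Omega=B$, then $\int_Bh\,g(|z|,u)\,dV\ge0$ for every bounded
Borel function $g\ge0$ that is nonincreasing in its first variable.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be the Lipschitz constant of $\psi$ multiplied by $\sup_\Omega|z|$.
Then
\begin{equation}\label{eq:psi}
 \psi(x,y)\ge-L(1-|\tau|)\ge L\log|\tau|
 \quad\text{if }0<|\tau|\le1\text{ and }(x/\tau,y)\in\partial\Omega.
\end{equation}
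Consider the function equal to $\max\{u(x/\tau,y)+L\log|\tau|,\psi(x,y)\}$
where $\tau\ne0$ and $(x/\tau,y)\in\Omega$, and to $\psi$ elsewhere in
$\Omega\times\D$. It is plurisubharmonic by \eqref{eq:psi}, and is a
competitor for $U$. Hence
$$
 \kappa_s(x,y)=\frac{u(x,y)-U(e^{-s}x,y,e^{-s})}{s}\le L
 \quad\text{on }\Omega.
$$
By the convexity noted above, $\kappa_s$ is nonnegative and increases as
$s\downarrow0$. So it converges in $L^1(\Omega)$.

Next, $u\in W_0^{1,2}(\Omega)$. Indeed, $v=\max\{u-\delta,\psi\}$ equals
$\psi$ near the boundary, so
$\int|\nabla v|^2=\int(-v)\Delta v\le\|\psi\|_\infty\int\Delta\psi$
uniformly in $\delta>0$. Extend $u$ and $\kappa_s$ by zero, and let
$T_s(x,y)=(e^sx,y)$. On $T_s^{-1}\Omega$,
$$
 \frac{u-u_{e^{-s}}}s=\frac{u-u\circ T_s}s+\kappa_s\circ T_s.
$$
On the rest of $\Omega$, whose measure tends to zero, the two sides differ
by at most $L$, by \eqref{eq:psi}. The first term on the right converges in
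$L^1$ because $u$ is a compactly supported Sobolev function. The second
converges because dilations act continuously on $L^1$. Thus $h$ exists.

By \eqref{eq:energy} and \eqref{eq:constant-energy},
$\int(u-u_r)(dd^cu)^n\le0$. This gives (1).

For (2), first let $g\ge0$ be continuous, with primitive $G$. Since
$u_r\to u$ uniformly, $(G(u)-G(u_{e^{-s}}))/s$ tends to $h\,g(u)$ in $L^1$.
Fubini's theorem, \eqref{eq:monotone} and Fatou's lemma give
\begin{align*}
 \int_\Omega h\,g(u)\,dV
 &=\lim_{s\downarrow0}\int_{-\infty}^0\int g(t)\,
 \frac{A_{t,y}(e^{-s})-A_{t,y}(1)}s\,dy\,dt
 \ge\int_{-\infty}^0\int g(t)\,q(t,y)\,dy\,dt,
\end{align*}
where $q(t,y)=\liminf_{j\to\infty}j\,(A_{t,y}(e^{-1/j})-A_{t,y}(1))\ge0$.
The outer terms are integrals of $g$ against two fixed finite measures on
$\R$, the first possibly signed. The inequality between them therefore
extends to bounded Borel $g\ge0$. If the left side vanishes, then $q=0$
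almost everywhere on $\{g(t)>0\}$. At such a point $A_{t,y}(1^-)=A_{t,y}(1)$
by \eqref{eq:monotone}, and Lemma~\ref{lem:sections} applies.

For (3), the intersection of $D_{t,y}$ with $\{|x|^2+|y|^2<R^2\}$ is again
balanced and pseudoconvex, or empty. The proof of (2) thus gives
$\int_{B\cap\{|z|<R\}}h\,g(u)\,dV\ge0$ for all $R$ and all bounded Borel
$g\ge0$. Summing, we obtain (3) for the indicator of $\{r<R(t)\}$ whenever
$R(t)$ is Borel with finitely many values. For general $g$ and $c>0$, the
set $\{r:g(r,t)>c\}$ is an initial interval. Round its endpoint to a
multiple of $2^{-j}$, strictly upward if the endpoint belongs to the interval
and downward otherwise. This exhibits $1_{\{g>c\}}$ as a pointwise limit of
such indicators. Integration in $c$ proves (3).
\end{proof}

\section{Symmetry for positive densities and its consequences}
\label{sec:symmetry}

We detect invariance by Jensen's inequality. If $w$ is continuous on
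$\overline\D$ and subharmonic in $\D$, then
\begin{equation}\label{eq:jensen}
 e^{w(0)}\le\frac1{2\pi}\int_0^{2\pi}e^{w(e^{i\theta})}\,d\theta,
 \quad\text{with equality only if $w$ is constant on }\partial\D.
\end{equation}
Since solutions are bounded, we may assume from now on that $f$ is bounded.

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Assertions (1) and (2) of Proposition~\ref{prop:variation} give
$\int h\,f(u)\,dV=0$. As $f$ is positive,
\begin{equation}\label{eq:all-levels}
 A_{t,y}\text{ is constant on }(0,1]\text{ for almost every }(t,y)
 \text{ with }t<0,\ A_{t,y}(1)>0.
\end{equation}
Fix $y$ such that this holds for almost every $t$. Put
$m=\min u(\cdot,y)$ and $v(x,\tau)=\max\{U(x,y,\tau),m\}$. Since
$A_{t,y}(1)>0$ for $t>m$, the functions $v(\cdot,r)$ with $0<r\le1$ are
equimeasurable. Letting $r\to0$, we obtain for every $\theta$
$$
 \int e^{v(x,0)}\,dx=\int e^{u(x,y)}\,dx=\int e^{v(x,e^{i\theta})}\,dx,
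$$
where the integrals are over the slice of $\Omega$. So equality holds in
\eqref{eq:jensen} for each $w=v(x,\cdot)$, and
$v(x,e^{i\theta})=u(e^{-i\theta}x,y)$ is independent of $\theta$. This is
true for almost every $y$, and for every $y$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Take $k=1$ in arbitrary unitary coordinates. Given $\eta>0$, choose $R<1$
with $\{u\le-\eta\}\subset\{|z|<R\}$, and put
$f_0(t)=f(R,t)1_{\{t\le-\eta\}}$. On $B$,
$$
 f(|z|,u)=f_0(u)+\max\{f(|z|,u)-f_0(u),0\}.
$$
The three assertions of Proposition~\ref{prop:variation} force
$\int h\,f_0(u)\,dV=0$. Since $\eta$ is arbitrary, \eqref{eq:all-levels}
holds, and the preceding proof gives $u(e^{i\theta}x,y)=u(x,y)$. By the
spectral theorem, these rotations in all unitary coordinate systems generate
the unitary group. Hence $u$ is radial.
\end{proof}

The next proof begins with the geodesic argument of \cite{BB22,GKY}. We
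settle its equality case by means of distribution functions, which avoids
the eigenvalue bound used in \cite{GKY}.

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
Let $\varphi_0,\varphi_1\in\K$ be solutions. They are circle-invariant by
Theorem~\ref{thm:circle} with $k=n$. Apply Proposition~\ref{prop:envelope}
on $\{1<|\tau|<e\}$, with data $\varphi_0$ and $\varphi_1$ on the two
circles. The envelope is invariant under rotations of $z$ and of $\tau$
separately. Its slices $\varphi_s$ at $\tau=e^s$ are convex in $s$. They are
uniformly Lipschitz in $s$, since $\varphi_0-Cs$ and $\varphi_1-C(1-s)$ are
competitors for large $C$. The energy $E(\varphi_s)$ is affine. Put
$\Lambda(s)=\gamma^{-1}\log\int_\Omega e^{-\gamma\varphi_s}dV_0$. At
$s=0$ and $s=1$, equation \eqref{eq:mean-field} gives
$\Lambda'(s)=-\int\dot\varphi_s(dd^c\varphi_s)^n$ for the one-sided
derivatives. By \eqref{eq:energy},
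\begin{equation}\label{eq:slopes}
 \Lambda'(0)\le\frac{E(\varphi_1)-E(\varphi_0)}{n+1}\le\Lambda'(1).
\end{equation}

Let $V_s(t)=|\{\varphi_s<t\}|$. The set
$\{(z,w_1,w_2):\varphi_{\re w_1}(z)<\re w_2\}$ over $0<\re w_1<1$ is
pseudoconvex with balanced fibres. By \eqref{eq:berndtsson},
$p_s(t)=e^{-\gamma t}V_s(t)$ is log-concave in $(s,t)$. This extends to
$0\le s\le1$ by Fatou's lemma. Since
$e^{\gamma\Lambda(s)}=\gamma\int_\R p_s\,dt$, Pr\'ekopa's theorem makes
$\Lambda$ concave, and \eqref{eq:slopes} makes it affine.

Thus $p_0,p_{1/2},p_1$ give equality in the Pr\'ekopa--Leindler inequality.
By Dubuc's theorem \cite{Dubuc}, they agree almost everywhere up to
translations and positive factors. The same is then true of
$V_0(t),V_{1/2}(t),V_1(t)$. Each of these functions equals $|\Omega|$ for
$t>0$ and is smaller for $t<0$, so the translations and factors are trivial.
Hence $\varphi_0,\varphi_{1/2},\varphi_1$ are equimeasurable. Integrating
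$$
 e^{\varphi_{1/2}}\le e^{(\varphi_0+\varphi_1)/2}
 \le\tfrac12(e^{\varphi_0}+e^{\varphi_1})
$$
now gives $\varphi_0=\varphi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PS}]
First let $u\in\K$, and let $\omega$ be a modulus of continuity for $u$ and
$\psi$. Let $\mathcal S$ consist of the $v\in\K$ that have modulus $\omega$
and energy $E(u)$, and satisfy $\int\chi(v)\,dV\le\int\chi(u)\,dV$ for all
continuous nondecreasing $\chi$. The last condition says that
$|\{v<t\}|\ge|\{u<t\}|$ for all $t$. The set $\mathcal S$ contains $u$ and
is compact in $C(\overline B)$, so some $v\in\mathcal S$ minimizes
$\int e^v\,dV$.

Deform $v$ as in Section~\ref{sec:envelope}, with $k=1$ in any unitary
coordinates. Proposition~\ref{prop:envelope}, \eqref{eq:constant-energy} and
\eqref{eq:monotone} show that $v_r\in\mathcal S$ for $r>0$, and hence for
$r=0$. By \eqref{eq:jensen}, $\int e^{v_0}<\int e^v$ unless $v$ is invariant
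under rotation of $x$. Therefore $v$ is radial.

A general $u\in\mathcal E^1(B)$ is a decreasing limit of functions
$u^j\in\mathcal E_0(B)\cap C(\overline B)$ \cite[Theorem~2.1]{Ceg04}. Taking
maxima, we may assume that $u^j\ge j(|z|^2-1)$. The energy is monotone, so
$E(u^j)\le E(u)$. The first part gives radial functions
$\phi_j(\log|z|^2)$, where $\phi_j$ is convex and nondecreasing and
$\phi_j(0)=0$. The energy of such a function is
$\int_{-\infty}^0(\phi_j')^{n+1}$. The $\phi_j$ are thus equicontinuous, and
a subsequence converges locally uniformly to some $\phi$ with
$\int(\phi')^{n+1}\le E(u)$. Then $v=\phi(\log|z|^2)$ lies in
$\mathcal E^1(B)$, $E(v)\le E(u)$, and $|\{v\le t'\}|\ge|\{u<t'\}|$ for all
$t'$. Letting $t'\uparrow t$ proves the first assertion.

For \eqref{eq:volume}, suppose that $|\{u<t\}|=e^{-n\ell}>0$. Apply the first
assertion to $\max\{u,t\}$, whose energy is at most $|t|\lambda^n$. The
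resulting profile has $\phi(-\ell)\le t$. By H\"older's inequality,
$$
 |t|^{n+1}\le\Bigl(\int_{-\ell}^0\phi'\Bigr)^{n+1}\le\ell^n|t|\lambda^n,
$$
so $\ell\ge|t|/\lambda$.
\end{proof}

\section{Nonlinearities that vanish}\label{sec:vanishing}

From now on $\Omega=B$, $k=1$, and $u\not\equiv0$ is a solution as in
Theorem~\ref{thm:main}(1). Proposition~\ref{prop:variation} now controls
only the levels in
$$
 S=\{t\in(\min u,0):f(t)>0\}.
$$
We show that almost all the corresponding sublevel sets are ellipsoids, and
then use \eqref{eq:volume} to identify them as centered balls. Put
$$
 \Omega_t=\{u<t\},\qquad
 \lambda(t)=\Bigl(\int_{\Omega_t}(dd^cu)^n\Bigr)^{1/n}.
$$
The comparison principle gives $\lambda(t)>0$ for $\min u<t\le0$.

We shall pass to limits in the following way. Suppose that restrictions
$v_j$ of functions in $\K$ to complex lines, extended by zero, converge
uniformly to such a restriction $v$. Let $t<0$, let each $\{v_j<t\}$ be a
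disc, and let $\{v<t\}$ be nonempty. Any subsequential limit $\Delta$ of the
discs, taken open, satisfies $\{v<t\}\subset\Delta\subset\{v\le t\}$. The
maximum principle gives $\{v<t\}=\Delta$. We call this the \emph{limit
argument}.

\begin{lemma}\label{lem:tube}
Let $t<0$, and suppose that $A_{t,y}\equiv\pi\rho^2>0$ on $(0,1]$. Then
there is $a\in\C$ such that
\begin{equation}\label{eq:tube}
 \{x:U(x,y,\tau)<t\}=\{x:|x-a\tau|<\rho\}\qquad(|\tau|\le1).
\end{equation}
\end{lemma}

\begin{proof}
Let $p$ be the Minkowski function of $D_{t,y}$. It is absolutely homogeneous
of degree one, and $\log p$ is plurisubharmonic on $\C^2$. The section at
$\tau=0$ is a disc of radius $1/p(1,0)$, so $p(1,0)\ge1/\rho$ by Fatou's
lemma. Fix $0<r<1$, and let $O$ be the section at $\tau=r$. For
$x\in\overline O$, the function $\zeta\mapsto U(\zeta x,y,\zeta r)$ is at
most $t$ on $\partial\D$ and less than $t$ at zero. It is therefore less than
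$t$ in $\D$, which means that $p(x,r)\le1$.

We use the estimate of Ahlfors and Beurling \cite{AB} for the continuous
function
$$
 C(x)=\frac1\pi\int_O\frac{d\vol(\xi)}{x-\xi}.
$$
The positive superlevel sets of $\xi\mapsto\re(e^{i\theta}/(x-\xi))$ are
discs. Comparing $O$ with the one of area $\pi\rho^2$ gives $|C(x)|\le\rho$,
with equality only if $O$ is a disc up to a null set.

The function
$$
 p(x,r)|C(x)|=p(1,r/x)\,|xC(x)|
$$
is subharmonic off $\overline O$, including at infinity, where its value is
$p(1,0)\rho^2\ge\rho$. Its upper limits at $\overline O$ are at most
$\max|C|\le\rho$. By the maximum principle $\max|C|=\rho$, so $O$ agrees up
to a null set with a disc $\{|x-b|<\rho\}$, and the two have the same
closure. Outside this closure $C(x)=\rho^2/(x-b)$, and the displayed function
is identically $\rho$. Thus $p(x,r)=|x-b|/\rho$ for $|x-b|>\rho$.

Homogeneity now gives \eqref{eq:tube} for $0<|\tau|<r$, with $a=b/r$. In
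particular $a$ does not depend on $r$. The cases $\tau=0$ and $|\tau|=1$
follow from the limit argument.
\end{proof}

A complex ellipsoid is a set $\{P<1\}$, where $P(z)=Q(z-c)$ and $Q$ is a
positive definite Hermitian form. The set determines $P$.

\begin{proposition}\label{prop:ellipsoid}
There is a Borel set $\Gamma\subset S$, with $S\setminus\Gamma$ of Lebesgue
measure zero, such that for every $t\in\Gamma$ the set $\Omega_t$ is a
complex ellipsoid $\{P_t<1\}$ and
\begin{equation}\label{eq:outside}
 u\ge t+\lambda(t)\log P_t\quad\text{on }B\setminus\Omega_t.
\end{equation}
\end{proposition}

\begin{proof}
Choose a countable dense set of complex directions. For each of them, take
unitary coordinates with that direction as the $x$-axis and form the envelope
$U$. Proposition~\ref{prop:variation} gives $\int h\,f(u)\,dV=0$. By its
equality statement and Lemma~\ref{lem:tube}, there is a Borel set
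$\Gamma_0\subset S$ of full measure with the following property. For
$t\in\Gamma_0$ and each chosen direction, \eqref{eq:tube} holds for almost
every line $\C\times\{y\}$ that meets $\Omega_t$. By the limit argument, it
holds for every such line.

Taking $\tau=1$ and applying the limit argument to the directions, we see
that every complex line meeting $\Omega_t$ does so in a disc. In particular
$\Omega_t$ is convex. By convexity, each nonempty line section of
$\overline{\Omega_t}$ is a Hausdorff limit of sections through interior
points, so it is a closed disc or a point. Arocha, Bracho and Montejano
proved that a convex body with this property is a complex ellipsoid
\cite{ABM}. Thus $\Omega_t=\{P_t<1\}$ for $t\in\Gamma_0$.

The coefficients of $P_t$ are smooth functions of finitely many values of
the support function of $\Omega_t$, and these values are monotone in $t$. We
may therefore choose a Borel set $\Gamma\subset\Gamma_0$ of full measure,
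consisting of density points of $\Gamma_0$ at which $s\mapsto P_s$ is
differentiable along $\Gamma_0$. Fix $t\in\Gamma$, and let $\dot P$ be the
derivative at $t$.

\medskip\noindent\emph{The circles expand concentrically.}
Fix a line in a chosen direction that meets $\Omega_t$, and put
$v(x,\tau)=U(x,y,\tau)$. For $s\in\Gamma_0$ near $t$, let $a(s),\rho(s)$ be
the parameters in \eqref{eq:tube}. Write $a,\rho$ for their values at $t$ and
$a',\rho'$ for their derivatives. The discs are nested, so $|a'|\le\rho'$.
Also $\rho'>0$, because $v(\rho(s),0)=s$ and the radial subharmonic function
$v(\cdot,0)$ is locally Lipschitz away from zero.

Let $|\zeta|=1$, let $\delta$ be real and small, and let $s\in\Gamma_0$ with
$s-t=O(\delta)$. By \eqref{eq:tube}, the inequality
$v(a\tau+(\rho+\delta)\zeta,\tau)<s$ takes the form
$$
 \delta<(s-t)\bigl(\rho'+\re(a'\tau\bar\zeta)\bigr)+o(\delta).
$$
Since $t$ is a density point, every number $t+O(\delta)$ lies within
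$o(\delta)$ of $\Gamma_0$. It follows that
\begin{equation}\label{eq:expansion}
 v(a\tau+(\rho+\delta)\zeta,\tau)
 =t+\frac{\delta}{\rho'+\re(a'\tau\bar\zeta)}+o(\delta),
\end{equation}
locally uniformly for $\tau\in\D$. The left side is subharmonic in $\tau$.
Taking $\zeta=1$ and $\delta\uparrow0$, we find that
$-1/(\rho'+\re(a'\tau))$ is subharmonic. Its Laplacian at zero is
$-2|a'|^2/(\rho')^3$. Hence $a'=0$.

Now let $(x,y)\in B$ with $\sigma_0=\log(|x-a|/\rho)>0$. The function
$\sigma\mapsto v(e^{-\sigma}x,e^{-\sigma})$ is convex on $[0,\infty)$. By
\eqref{eq:expansion}, it has value $t$ and derivative $-\rho/\rho'$ at
$\sigma_0$. Comparing its value at zero with the tangent line gives
\begin{equation}\label{eq:line}
 u(x,y)\ge t+\frac\rho{\rho'}\log\frac{|x-a|}\rho.
\end{equation}

\medskip\noindent\emph{The slope is constant.}
On the same line, $P_s-1=b(s)(|x-a(s)|^2-\rho(s)^2)$ with $b(s)>0$. Since
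$a'=0$, we have $\dot P=-2b(t)\rho\rho'<0$ on the whole circle
$|x-a|=\rho$. By continuity, $\dot P$ is constant on the intersection of
$\partial\Omega_t$ with any complex line meeting $\Omega_t$. Any two points
of $\partial\Omega_t$ lie on such a line. Therefore $\dot P=-1/\alpha$ on
$\partial\Omega_t$, for a constant $\alpha>0$. On a line through the center,
$P_t=|x-a|^2/\rho^2$, so $\rho/\rho'=2\alpha$. The directions being dense,
\eqref{eq:line} yields $u\ge t+\alpha\log P_t$ on $B\setminus\Omega_t$.

It remains to show that $\alpha\ge\lambda(t)$. Let
$\alpha<\alpha_1<\alpha_2$. For small $\delta>0$, choose $s\in\Gamma_0$ with
$s=t-\alpha_1\delta+o(\delta)$. At all points where $P_t=1-\delta$,
$$
 P_s=1-\delta+\alpha_1\delta/\alpha+o(\delta)>1,
 \quad\text{and so}\quad u\ge s\ge t+\alpha_2\log P_t.
$$
Thus $u-t\ge\alpha_2\max\{\log P_t,-1\}$ near the boundary of $\Omega_t$,
inside that domain. Both functions vanish on $\partial\Omega_t$, and the
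second has total mass $\alpha_2^n$. The comparison principle gives
$\lambda(t)\le\alpha_2$. Let $\alpha_2\downarrow\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We first check that $(dd^cu)^n$ does not charge $u^{-1}(Z)$ when
$Z\subset\R$ is a Borel null set. Since $u$ is a Sobolev function,
$\nabla u=0$ almost everywhere on $u^{-1}(Z)$ \cite[Theorem~6.19]{LL}. When
the Laplacian of a function is a measure, its absolutely continuous part
vanishes almost everywhere on the set where the gradient is zero
\cite[Theorem~1.1]{APR}. On the other hand, the mixed Monge--Amp\`ere
inequality \cite{Dinew} gives
$$
 dd^cu\wedge(dd^c|z|^2)^{n-1}\ge f(u)^{1/n}\,dV_0.
$$
So $f(u)=0$ almost everywhere on $u^{-1}(Z)$. It follows that $\lambda$ is
continuous and that
\begin{equation}\label{eq:carried}
 (dd^cu)^n=(1_\Gamma f)(u)\,dV_0.
\end{equation}
In particular, $\lambda$ is constant on every interval that misses $\Gamma$.

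Fix $t\in\Gamma$ and $\eta>0$. By these two properties of $\lambda$, there are
$t=t_0<t_1<\dots<t_N=0$, with $t_j\in\Gamma$ for $j<N$, such that
$1/\lambda(t_j)-1/\lambda(t_{j+1})\le\eta$. Write the support function of the
ellipsoid $\Omega_{t_j}$ as $\re\langle c_j,\xi\rangle+H_j(\xi)$, where $c_j$
is its center and $H_j$ is even. Since $\Omega_0=B$, we have $c_N=0$ and
$H_N(\xi)=|\xi|$.

Put $\beta_j=(t_{j+1}-t_j)/(2\lambda(t_j))$. By \eqref{eq:outside},
$\Omega_{t_{j+1}}\subset c_j+e^{\beta_j}(\Omega_{t_j}-c_j)$. Comparing
support functions at $\xi$ and $-\xi$ gives
$$
 H_{j+1}(\xi)+|\re\langle c_{j+1}-c_j,\xi\rangle|\le e^{\beta_j}H_j(\xi).
$$
A complex affine map takes $\Omega_{t_{j+1}}$ to $B$ and preserves both
Monge--Amp\`ere mass and ratios of volumes. Applying \eqref{eq:volume} to
$u-t_{j+1}$ on this ellipsoid gives
$$
 |\Omega_{t_j}|\le e^{-n(t_{j+1}-t_j)/\lambda(t_{j+1})}\,|\Omega_{t_{j+1}}|.
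$$
Iterate both inequalities and let $\eta\to0$. With
$\beta=\frac12\int_t^0ds/\lambda(s)$, we obtain
$$
 |\xi|+|\re\langle c_0,\xi\rangle|\le e^\beta H_0(\xi)
 \quad(\xi\in\C^n),\qquad |\Omega_t|\le e^{-2n\beta}.
$$
The ellipsoid $e^\beta(\Omega_t-c_0)$ thus contains $B$ and has volume at
most $|B|$. So it equals $B$, and the first inequality then forces $c_0=0$.

For every $t\in\Gamma$, therefore, $\Omega_t$ is a ball centered at the
origin. By \eqref{eq:outside}, $\{u=t\}$ is exactly its boundary sphere. The
measure \eqref{eq:carried} is then invariant under the unitary group. For
each unitary map $R$, the functions $u$ and $u\circ R$ have the same
Monge--Amp\`ere measure and the same boundary values. They coincide by the
comparison principle, so $u$ is radial.
\end{proof}

\end{document}
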